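\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amssymb,mathtools,booktabs}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Harmonicity and Classification of Minimal Cubic Hypercones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible minimal cubic hypercones whose equation is
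harmonic or has a nonzero real critical point. They are the Clifford
cubics and fifteen further cubics. An expansion at an extremal critical
point shows that the second hypothesis implies the first. A quaternion
relation in a module over a rank-three Jordan algebra shows that there
are exactly twelve exceptional radial cubics, which settles Hsiang's
radial classification problem. There are exactly three nonradial
harmonic cubics. The area-minimizing members of the whole class form a
Clifford range and eight sporadic cones. Nonharmonic cubics with smooth
link are not excluded here.
\end{abstract}
\maketitle

\section{Introduction}

Cubic equations give the first algebraic minimal hypercones beyond the
quadrics, and many of these cones minimize area although their
singularities are not isolated. Their study goes back to Hsiang
\cite{Hsiang}. For a function $F$ on a Euclidean space $V=\R^N$, put
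\[
 \cL(F)=|\nabla F|^2\Delta F-\Hess F(\nabla F,\nabla F).
\]
The regular zero set of a real irreducible cubic form is minimal exactly when
\begin{equation}\label{eq:min}
 \cL(F)=-qF
\end{equation}
for a quadratic form $q$. By a \emph{minimal cubic} we mean a real
irreducible cubic solution of \eqref{eq:min} which is \emph{essential}:
no nonzero constant vector field annihilates it. It is \emph{radial} if
$q$ is a multiple of $|x|^2$. Two cubics are \emph{congruent} if they
differ by an isometry and a nonzero factor. Hsiang asked for the list of
radial cubics up to congruence.

Peng--Xiao \cite{PX} and Tkachev \cite{TkCliff,TkClass} showed that the
radial cubics consist of the \emph{Clifford cubics}
\[
 \sum_{i=0}^r z_i\ip{A_iy}{y},\qquad y\in\R^{2m},\quad r\ge1,\quad
 A_i=A_i^T,\quad A_iA_j+A_jA_i=2\delta_{ij},
\]
and \emph{exceptional} cubics of finitely many numerical types. Cui
\cite{Cui} found three nonradial harmonic examples. He proved that the
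smallest Laplacian algebra of a harmonic minimal cubic has at most five
generators, and that nonradial harmonic cubics occur only for
$N=8,14,26$. These results leave three questions: which exceptional
cubics exist, which nonradial harmonic cubics exist, and whether
harmonicity must be assumed.

\subsection{The classification}
Let $\K_d=\R,\mathbb C,\mathbb H,\mathbb O$ for $d=1,2,4,8$, and let
$J_d=\Herm_3(\K_d)$. Hermitian matrices carry the trace metric, and a
subscript $0$ denotes the trace-free part.

\begin{maintheorem}[Classification of minimal cubics]\label{thm:main}
Let $F$ be a minimal cubic. Suppose that $F$ is radial, or harmonic, or
has a nonzero real critical point. Then $F$ is congruent to a Clifford
cubic or to exactly one of the fifteen cubics in Table~\ref{tab}.
\end{maintheorem}

\begin{table}[ht]
\centering\small
\caption{The minimal cubics of Theorem~\ref{thm:main} outside the
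Clifford family. The type is defined in Section~\ref{sec:known}.}\label{tab}
\begin{tabular}{@{}lllll@{}}
\toprule
Cubic&Space&Type&$N$&Minimizing $N$\\
\midrule
$\det x$ (Cartan)&$(J_d)_0$&$(d+1,0)$&$5,8,14,26$&$14,26$\\
$\operatorname{Re}\tr x^3$&$\Herm_4(\K_d)_0$, $d\le4$&$(0,3d+2)$&$9,15,27$&$27$\\
$\operatorname{Re}\det x$&$J_d\otimes\mathbb C$&$(1,3d+2)$&$12,18,30,54$&$18,30,54$\\
$\ip{a\times b}{c}$&$(\R^7)^3$&$(4,5)$&$21$&$21$\\
$\det x+\frac16u^*xu$&$(J_d)_0\oplus\K_d^3$, $d\le4$&nonradial&$8,14,26$&$26$\\
\bottomrule
\end{tabular}
\end{table}

All these cubics were known; see \cite{TkClass,NTV} for the first four
rows and \cite[Section~11.1]{Cui} for the last. The assertion is that
there are no others. It sharpens the five-generator theorem of
\cite{Cui} to an explicit list, and extends that theorem to all minimal
cubics with a singular point away from the vertex.

\subsection{Harmonicity at a critical point}
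Tkachev proved that radial cubics are harmonic and asked whether a
nonharmonic irreducible solution of \eqref{eq:min} exists
\cite[Theorem~1 and the following remark]{TkClass}. There is none with
a singular link.

\begin{maintheorem}[Critical points force harmonicity]\label{thm:harm}
A minimal cubic with a nonzero real critical point is harmonic.
\end{maintheorem}

Definiteness of the metric is needed. For the Lorentzian metric
$-dw^2+|dz|^2+|dy|^2$, the irreducible singular cubic
$F=w|y|^2+z_1(y_1^2-y_2^2)+2z_2y_1y_2$ has
$\cL(F)=8(w^2-|z|^2)F$ and $\Delta F=4w$.

\subsection{Exceptional radial cubics}
The classification in \cite{TkClass} left undecided the six types
\[
 (2,5),\quad(5,8),\quad(9,8),\quad(3,14),\quad(3,26),\quad(7,26).
\]
Fox and Tkachev \cite{FT} report that an unpublished manuscript of
Tkachev excludes $(2,5)$ and $(3,14)$, and they describe existence and
uniqueness as unsettled in other dimensions. Undecided types still
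appear in \cite{Tk26}. We treat all types at once, without using the
earlier exclusions.

\begin{maintheorem}[Hsiang's radial problem]\label{thm:rad}
Up to congruence there are exactly twelve exceptional radial cubics,
namely those in the first four rows of Table~\ref{tab}.
\end{maintheorem}

\subsection{Area minimization}
The variational behavior of each listed cone is known
\cite{Cui,Lawlor,Wang}. Completeness of the list gives the following.

\begin{maintheorem}[Area-minimizing cubic cones]\label{thm:area}
Let $F$ be as in Theorem~\ref{thm:main}. The oriented boundary of
$\{F<0\}$ is area minimizing if and only if $F$ is congruent to a
Clifford cubic with $m\ge4$, $r\ge3$, $(m,r)\ne(4,3)$, or to one of the
eight cubics in the last column of Table~\ref{tab}. In all these cases it
is strictly area minimizing. The least ambient dimension is $13$.
\end{maintheorem}

\begin{remark}[The remaining case]
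We have not been able to remove the hypothesis of Theorem~\ref{thm:main}
entirely. A minimal cubic outside the list would be nonharmonic and would
have a smooth embedded link. It would therefore be a counterexample to the
conjecture in \cite[Section~1.1]{Cui} that regular algebraic minimal
hypersurfaces of spheres are isoparametric. That conjecture in degree three
is all that is missing.
\end{remark}

Section~\ref{sec:prelim} states the results we quote.
Section~\ref{sec:harm} proves Theorem~\ref{thm:harm}, and
Section~\ref{sec:rad} proves Theorem~\ref{thm:rad}.
Section~\ref{sec:end} treats the nonradial case and completes the proofs.

\section{Metrized Algebras and Known Normal Forms}\label{sec:prelim}

\subsection{Multiplication and Jordan algebras}
As in \cite[Chapter~6]{NTV}, a cubic defines a commutative product by
$\ip{xy}{z}=D^3F[x,y,z]$. Thus $\nabla F=x^2/2$, and $\Hess F$ is the
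operator $L_x$ of multiplication by $x$. We write $\{\,,\}$ for the
anticommutator.

On $J=J_d$ we denote the Jordan product by $\bullet$ and the unit by
$\one$, and we put $x^\#=\nabla\det x$. For $\eta,\xi\in H:=J_0$, let
$\eta*\xi$ be the trace-free part of $\eta\bullet\xi$. Every element is
diagonal in some Jordan frame, and all frames are conjugate under
automorphisms \cite[Chapters~III--IV]{FK}. Diagonalization gives
\begin{equation}\label{eq:jordan}
\begin{gathered}
 (t\one+\eta)^\#=(t^2-\tfrac16|\eta|^2)\one-t\eta+\eta*\eta,\\
 \det(t\one+\eta)=t^3-\tfrac12t|\eta|^2+\det\eta,\qquad
 \eta*(\eta*\eta)=\tfrac16|\eta|^2\eta .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:rep}
Let $\eta\mapsto S_\eta$ be a linear map from $H$ to the symmetric
operators on a Euclidean space of dimension $3d$, with
$S_\eta^2=S_{\eta*\eta}+\frac13|\eta|^2$. Then $d\le4$, and $S_\eta$ is
orthogonally equivalent to matrix multiplication by $\eta$ on $\K_d^3$.
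\end{lemma}

\begin{proof}
The map $t\one+\eta\mapsto t+S_\eta$ is a unital Jordan homomorphism.
There is none for the simple exceptional algebra $J_8$. For $d\le4$ it
extends to the associative algebra $M_3(\K_d)$ \cite[Chapter~III]{Jac},
whose only simple module is $\K_d^3$. By irreducibility, the inner product
making $J$ self-adjoint is unique up to a factor.
\end{proof}

\subsection{The radial and nonradial normal forms}\label{sec:known}
The first statement is the normal form of Peng--Xiao \cite{PX} and
Tkachev \cite[Theorems~1--4, Propositions~3.1 and~3.4]{TkClass}. We have
divided it by $3\sqrt3$ and written its Cartan component as a determinant.

\begin{proposition}\label{prop:nf}
A radial minimal cubic is harmonic. Suppose it is neither a Clifford nor
a Cartan cubic, and scale it so that $q=2|x|^2$. Then there is an
orthogonal splitting $V=J_d\oplus Z\oplus W$, with
$\dim W=2\dim Z+3d$, in which
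\begin{equation}\label{eq:nf}
\begin{split}
 F(t\one+\eta+z+w)={}&\det(t\one+\eta)+t\bigl(\tfrac12|w|^2-|z|^2\bigr)\\
 &+\tfrac1{\sqrt3}\ip{u_\eta z}{w}
 +\tfrac12\ip{S_\eta w}{w}+\tfrac12\ip{N_zw}{w}.
\end{split}
\end{equation}
Here $u_\eta:Z\to W$ and the symmetric operators $S_\eta,N_z$ on $W$ are
linear in their subscripts.
\end{proposition}

The \emph{type} of $F$ is $(n_1,n_2)=(\dim Z,3d+2)$. Cartan cubics have
$n_2=0$. The second statement is proved in \cite[Sections~9.5--9.6]{Cui}.

\begin{proposition}\label{prop:cui}
Let $F$ be a nonradial harmonic minimal cubic. After scaling there is an
orthogonal splitting $V=B\oplus U$ with $U\ne0$, $\dim B=\dim U+2$ and
$B^2\subset B$, $BU\subset U$, $U^2\subset B$. The restriction $F|_B$ is
harmonic. For $b\in B$ one has $|b^2|=|b|^2$, and $M_b=L_b|_U$ satisfies
$M_{b^2}=6M_b^2-\frac13|b|^2$.
\end{proposition}

\section{Critical Points and Harmonicity}\label{sec:harm}

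Throughout this section $F$ is a minimal cubic with a nonzero real
critical point. For radial cubics, the coordinates below give Tkachev's
degenerate form \cite[Theorem~5]{TkClass}.

\subsection{Expansion at a critical point}
Let $p$ be a unit critical point and write $x=zp+y$ with $y\perp p$. Then
\[
 F=zQ(y)+C(y),\quad Q=\tfrac12\ip{Ay}{y},\quad
 \Delta F=\tau z+\theta(y),\quad q=q_0z^2+2z\eta(y)+q_2(y),
\]
where $\tau=\tr A$ and $\theta=\Delta C$. Essentiality gives $A\ne0$. Put
$W=\ker A\subset p^\perp$, $g=\nabla C$, $E=\ip{Ay}{\nabla}$ and
$E_2=\ip{A^2y}{\nabla}$. The coefficients of $z^3,z^2,z,1$ in
\eqref{eq:min} are
\begin{gather}
 A^3-\tau A^2=\tfrac12q_0A,\label{eq:z3}\\
 (E^2+E_2-2\tau E-q_0)C=\theta|Ay|^2+2\eta Q,\label{eq:z2}\\
 (\tau-E)|g|^2-\ip{Ag}{g}+2\theta\,EC+2\eta C
   +Q(q_2+\tau Q-2|Ay|^2)=0,\label{eq:z1}\\
 (Q^2+|g|^2)\theta-2Q\,EC-\Hess C(g,g)+q_2C=0.\label{eq:z0}
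\end{gather}
By \eqref{eq:z3}, $A$ has at most two distinct nonzero eigenvalues. If it
has two, say $\lambda_1,\lambda_2$ with multiplicities $k,l$, then
$\tau=\lambda_1+\lambda_2$, and so
\begin{equation}\label{eq:mult}
 (k-1)\lambda_1+(l-1)\lambda_2=0.
\end{equation}

The next argument is adapted from \cite[Appendix~B]{Cui}. See
\cite{FT26} for a related statement with radial weight.

\begin{lemma}\label{lem:MB}
If $\rank A\ge2$, then $q_0\ne0$ and $C|_W=0$. Near $p$ the critical set
of $F$ is a submanifold with tangent space $\R p\oplus W$ at $p$.
\end{lemma}

\begin{proof}
If $q_0=0$, every nonzero eigenvalue equals $\tr A$, so the rank is one.
Thus $q_0\ne0$, and \eqref{eq:z2} gives $C|_W=0$. Use coordinates
$(s,\omega)$ centered at $p$ along the image and the kernel of
$\Hess F(p)$. Solve $\partial_sF=0$ for $s=\psi(\omega)$, with
$\psi'(0)=0$, and put $f=F(\psi(\omega),\omega)$. If $f\not\equiv0$, it
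vanishes to some order $j\ge3$. On the graph $\nabla F=(0,\nabla f)$, so
$\cL(F)=O(|\omega|^{2j-2})$. But $qF$ has order exactly $j<2j-2$ there.
Hence $f\equiv0$, and the graph is the critical set.
\end{proof}

\begin{lemma}[Degenerate Hessians]\label{lem:deg}
Either $F$ is harmonic, or at every unit critical point $A$ has one
positive and one negative eigenvalue, each of multiplicity at least two.
\end{lemma}

\begin{proof}
By \eqref{eq:mult} there are three other cases to consider. Write $y=a+w$
with $w\in W$ and $a\perp W$.

\emph{Rank one.} Scale so that $Q=a^2/2$. Let $C_0=C|_W$, which is nonzero
by irreducibility. At $a=0$, \eqref{eq:z1} reads
$|\nabla C_0|^2=-2\eta C_0$, so every real zero of $C_0$ is critical.
Since $C_0$ changes sign, this forces $C_0=cw_1^3$ with $c\neq0$, and then
$\eta|_W=-\frac92cw_1$. Let $a^2\ell(w)$ be the part of $C$ quadratic in
$a$. Equation \eqref{eq:z2} gives $2\ell=(\theta+\eta)|_W$, while
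$\theta|_W=6cw_1+2\ell$. So $\eta|_W=-6cw_1$, a contradiction.

\emph{One nonzero eigenvalue, of multiplicity $k\ge3$.} Scale so that
$Q=|a|^2/2$. Then $\tau=k$ and $q_0=2-2k$. At $a=0$, \eqref{eq:z1} gives
$(k-1)|g|^2=0$. Hence $\Omega=\R p\oplus W$ consists of critical points, and
\begin{equation}\label{eq:linear}
 F=\tfrac12\ip{Z(\omega)a}{a}+C(a),\qquad\omega\in\Omega,
\end{equation}
with $Z$ linear. For $\omega$ near $p$ the matrix $Z(\omega)$ is positive
definite, so it is scalar by \eqref{eq:mult}. At $w=0$, \eqref{eq:z2}
shows that $|a|^2$ divides $(10-4k)C(a)$. Thus $|a|^2$ divides $F$, a
contradiction.

\emph{Rank two.} By Lemma~\ref{lem:MB}, the critical set has codimension
two near $p$. A real irreducible cubic is irreducible over $\mathbb C$.
By Bertini's theorem its general plane section is an irreducible plane
cubic, which has at most one singular point. So the codimension-two part
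of the critical set has degree one and equals $\Omega=\R p\oplus W$.

Thus \eqref{eq:linear} holds with $a\in\R^2$. The map $Z$ is injective by
essentiality, and its image contains no matrix of rank one, by the first
case. Hence $\dim\Omega\le2$. Minimal cones in $\R^3$ are locally planar,
so irreducibility gives $\dim\Omega=2$.

Given $a\ne0$, we can therefore choose the unit vector $p\in\Omega$ so
that $Q(a)=0$. Then $Aa\perp a$ and $|Aa|^2=\frac12q_0|a|^2$. At $y=a$ the
two sides of \eqref{eq:z2} are $\Hess C(Aa,Aa)+2q_0C$ and
$\Hess C(Aa,Aa)+3q_0C$. So $C(a)=0$ for all $a$.

Identify both planes with $\mathbb C$. For $a=e^{i\phi}$ we now have
$F=\ip{\omega}{\Gamma(\phi)}$ with
$\Gamma=c_0+c_+e^{2i\phi}+c_-e^{-2i\phi}$. By irreducibility, $\Gamma$
has no zero and its argument is not constant. At the zero $\omega=i\Gamma$
of $F$,
\[
 0=\cL(F)=|\Gamma|^2\ip{i\Gamma}{\Gamma''}
 -2\ip{\Gamma}{\Gamma'}\ip{i\Gamma}{\Gamma'}=|\Gamma|^4(\arg\Gamma)''.
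\]
So $\Gamma e^{-i(j\phi+\phi_0)}$ is real for some even integer $j\ne0$.
The frequencies of a real function are symmetric about zero. This forces
$\Gamma=c_\pm e^{\pm2i\phi}$, and $F$ is harmonic.
\end{proof}

\subsection{The normal form at an extremal critical point}
Assume the second alternative of Lemma~\ref{lem:deg}. The unit critical
points form a compact manifold. Choose $p$ to maximize $q$ on it, so that
$\eta|_W=0$. Scale $F$ so that the nonzero eigenvalues of $A$ are $\lambda$
and $-\mu$, with $\lambda,\mu>0$ and $\lambda+\mu=1$. Write
$y=(a,b,w)\in\R^k\oplus\R^l\oplus W$ accordingly, and put $u=|a|^2$,
$v=|b|^2$, $n=k+l-2$. Then
\[
 \tau=\lambda-\mu,\qquad q_0=2\lambda\mu,\qquad k=1+n\mu,\qquad l=1+n\lambda .
\]
We identify vectors with linear forms, and subscripts $a,b,w$ denote
components. Replacing $p$ by $-p$ exchanges $(a,\lambda,k)$ with
$(b,\mu,l)$. It will also exchange primed and unprimed objects, so every
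identity below has a \emph{mirror}.

The operator in \eqref{eq:z2} acts by a scalar on terms of bidegree
$(i,j)$ in $(a,b)$. This scalar is zero for $(1,0)$ and $(1,1)$. It is
$2\lambda$, $2\lambda^2$ and $\lambda(4+2\lambda)$ for $(2,0)$, $(2,1)$
and $(3,0)$. The right side of \eqref{eq:z2} is
$\lambda u(\lambda\theta+\eta)+\mu v(\mu\theta-\eta)$.

In particular, the terms of bidegrees $(2,0)$ and $(0,2)$ in $C$ sum to
$\frac12(\lambda u+\mu v)\theta_w$. Taking the Laplacian gives
$\theta_w=(k\lambda+l\mu)\theta_w$, so $\theta_w=0$. Therefore
\begin{equation}\label{eq:C}
 C=\ip{(P_a+P'_b)w}{w}+\ip{M(a,b)}{w}
   +u\bigl(\alpha(a)+\beta'(b)\bigr)+v\bigl(\beta(a)+\alpha'(b)\bigr).
\end{equation}
Here $P_a,P'_b$ are symmetric operators on $W$, linear in their subscripts,
and $M$ is bilinear with values in $W$. The vectors
$\alpha,\beta\in\R^k$ satisfy
\begin{equation}\label{eq:theta}
 \lambda\theta_a+\eta_a=(4+2\lambda)\alpha,\quad
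 \mu\theta_a-\eta_a=2\mu\beta,\quad
 \theta_a=(4+2\lambda)\alpha+2\mu\beta,
\end{equation}
and $\alpha',\beta'\in\R^l$ are their mirrors. Put
\[
 \gamma=\beta-\alpha,\qquad\delta=\mu\alpha+\lambda\beta,\qquad
 \sigma=(2+\lambda)\alpha+\lambda\beta,
\]
with mirrors $\gamma',\delta',\sigma'$. Comparing \eqref{eq:theta} with
$\theta_a(a)=2\tr P_a+(2k+4)\alpha(a)+2l\beta(a)$ gives
\begin{equation}\label{eq:trace}
 \tr P_a=-(n+1)\delta(a).
\end{equation}
Write $M_a=M(a,\cdot)$ and $M'_b=M(\cdot,b)$. Define $P(w)\in\R^k$ by
$\ip{P(w)}{a}=\ip{P_aw}{w}$, and let $q_W$ be the symmetric operator of
$q_2|_W$.

\begin{lemma}\label{lem:ids}
Put $\Xi=\frac\lambda2q_W-2(1+\lambda)P_\alpha-2\lambda P'_{\beta'}$.
The following statements and their mirrors hold.
\begin{enumerate}
\item[(a)] $\mu|P(w)|^2=\lambda|P'(w)|^2$.
\item[(b)] $4P_a^2-4\alpha(a)P_a+\lambda M_aM_a^T=u\,\Xi$.
\item[(c)] $P_aM(a,b)=-\lambda\gamma(a)M(a,b)+uM(\gamma,b)$.
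\item[(d)] $\delta\otimes\gamma'=\gamma\otimes\delta'$.
\item[(e)] If $\lambda\ne\mu$, then
$|M(a,b)|^2+4v\gamma(a)\delta(a)+4u\gamma'(b)\delta'(b)$ is a constant
multiple of $uv$.
\item[(f)] If $\delta\ne0$, then
$\lambda|\beta'|^2=\mu(|\alpha|^2+\lambda^2/4)$.
\item[(g)] $M(2\beta-\alpha,\beta')=0$.
\item[(h)] $\frac14\lambda\mu(\mu-\lambda)q_W=\mu^2P_\sigma-\lambda^2P'_{\sigma'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compare tridegrees in $(a,b,w)$. On tridegree $(i,j,\cdot)$ one has
$E=i\lambda-j\mu$. The gradient of $C$ has components
\[
 g_a=P(w)+M_b'^{\,T}w+2\bigl(\alpha(a)+\beta'(b)\bigr)a+u\alpha+v\beta,\qquad
 g_w=2P_aw+2P'_bw+M(a,b),
\]
and $g_b$ is the mirror of $g_a$. The first two terms of \eqref{eq:z1} equal
\[
 -(\mu+E)|g_a|^2+(\lambda-E)|g_b|^2+(\lambda-\mu-E)|g_w|^2 .
\]
Tridegree $(0,0,4)$ of \eqref{eq:z1} is (a). By \eqref{eq:theta},
tridegree $(2,0,2)$ is
\[
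 -(1+\lambda)\bigl(4\alpha(a)P_a+2uP_\alpha\bigr)
 -\lambda\bigl(M_aM_a^T+2uP'_{\beta'}\bigr)-4P_a^2
 +(8+4\lambda)\alpha(a)P_a+\tfrac\lambda2uq_W=0,
\]
which is (b). Tridegrees $(3,0,1)$, $(4,0,0)$ and $(3,1,0)$ determine three
components of $q_2$:
\begin{equation}\label{eq:q2}
\begin{aligned}
 q^{aw}&=8\ip{M(a,\beta')}{w},\\
 q^{aa}&=8\alpha(a)(5\alpha-\theta_a)(a)+cu,\quad
 c=\bigl(6+\tfrac2\lambda\bigr)|\alpha|^2+6|\beta'|^2+\tfrac\lambda2(1+2\lambda),\\
 q^{ab}&=16\bigl[2\mu\,\alpha(a)\beta'(b)+\lambda\,\beta(a)\beta'(b)
 -(2+\mu)\alpha(a)\alpha'(b)\bigr].
\end{aligned}
\end{equation}
The last expression minus its mirror is
$16[\delta(a)\gamma'(b)-\gamma(a)\delta'(b)]$. This proves (d).

Using the mirror of $q^{aw}$, tridegree $(2,1,1)$ becomes
\[
\begin{split}
 &\bigl[-8\lambda\alpha+4(\mu-\lambda)\beta+2\lambda(4+2\lambda)\alpha
 -4\mu^2\beta\bigr](a)\,M(a,b)\\
 &\qquad-4\lambda uM(\alpha,b)+4\lambda uM(\beta,b)-4\lambda P_aM(a,b)=0 .
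\end{split}
\]
The bracket equals $-4\lambda^2\gamma$, which gives (c).

Consider tridegree $(2,2,0)$ modulo $uv$. It contains
$(\mu-\lambda)|M(a,b)|^2$, and also $v$ times the following quadratic form
in $a$:
\[
 4(\mu-2\lambda)\alpha\beta+4(2\mu-\lambda)\beta^2
 +2\bigl[(4+2\lambda)\alpha-2\mu\theta_a\bigr]\beta-4\mu\alpha(5\alpha-\theta_a)
 =4(\mu-\lambda)\gamma\delta .
\]
The remaining terms are minus the mirror of this product. This proves (e).

In tridegree $(5,0,0)$ of \eqref{eq:z0}, the terms containing
$\alpha(a)^2$ cancel by \eqref{eq:q2}. What remains is $u^2$ times the
linear form
\[
\begin{split}
 &\bigl(\tfrac{\lambda^2}4+|\alpha|^2+|\beta'|^2\bigr)\theta_a
 +\bigl(c-3\lambda^2-14|\alpha|^2-12|\beta'|^2\bigr)\alpha-2|\beta'|^2\beta\\
 &\qquad=\tfrac2\lambda\bigl[\mu\bigl(|\alpha|^2+\tfrac{\lambda^2}4\bigr)
 -\lambda|\beta'|^2\bigr]\delta .
\end{split}
\]
This proves (f). Tridegree $(4,0,1)$ of \eqref{eq:z0}, divided by $u$, is
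\[
 (2\theta_a-8\alpha-4\beta)(a)\,M(a,\beta')-2uM(\alpha,\beta')-4P_aM(a,\beta')=0 .
\]
Here $2\theta_a-8\alpha-4\beta=-4\lambda\gamma$, so (c) gives (g).

Finally we take the Laplacian of (a). Let $(e_i)$ and $(f_j)$ be
orthonormal bases of $\R^k$ and $\R^l$, and put
$\mathbf M=\sum M(e_i,f_j)M(e_i,f_j)^T$. By \eqref{eq:trace} and (b), the
quadratic form $\frac12\Delta|P(w)|^2$ has the operator
\[
 4\sum_iP_{e_i}^2-2(n+1)P_\delta=4P_\alpha-\lambda\mathbf M+k\Xi-2(n+1)P_\delta .
\]
Multiply by $\mu$ and subtract the mirror. The terms $\mathbf M$ cancel,
and we obtain
\[
 \tfrac12\lambda\mu(k-l)q_W-2n\mu^2P_\sigma+2n\lambda^2P'_{\sigma'}=0 .
\]
Since $k-l=n(\mu-\lambda)$ and $n>0$, this is (h).
\end{proof}

\subsection{Vanishing of the Laplacian}
\begin{proof}[Proof of Theorem~\ref{thm:harm}]
We must show that $\lambda=\mu$ and $\theta_a=\theta_b=0$. When
$\lambda=\mu$ we have $\theta_a=5\alpha+\beta=2\sigma$, so (h) becomes
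\begin{equation}\label{eq:bal}
 P_{\theta_a}=P'_{\theta_b}.
\end{equation}

\emph{Case 1: $\delta=\delta'=0$.} Here $\alpha=-\lambda\gamma$ and
$\beta=\mu\gamma$. The last two terms of \eqref{eq:C} sum to
$2Q\cdot(\gamma'(b)-\gamma(a))$. By irreducibility and (a), $P$ and $M$ do
not both vanish. All $P_a$ and $P'_b$ are trace-free by \eqref{eq:trace}.
The trace of (b) thus gives $\tr q_W>0$, and then the trace of (h) gives
$\lambda=\mu$.

Now $\theta_a=-2\gamma$ and $\theta_b=-2\gamma'$. By symmetry it suffices
to exclude $\gamma\ne0$. From (g) we have $M(\gamma,\gamma')=0$. Then (c)
and its polarized mirror give
\[
 P_\gamma M(\gamma,b)=\tfrac12|\gamma|^2M(\gamma,b),\qquad
 P'_{\gamma'}M(\gamma,b)=-\tfrac12|\gamma'|^2M(\gamma,b).
\]
By \eqref{eq:bal}, $M_\gamma=0$. Put $e=\gamma/|\gamma|$ and
$\kappa=|\gamma|/2$, and let $a\perp e$ be any unit vector. From (b), (c)
and their polarizations,
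\[
 \Xi=4P_e(P_e+\kappa)=4P_a^2+\tfrac12M_aM_a^T,\qquad
 \{P_a,P_e+\tfrac\kappa2\}=0,\qquad P_eM_a=-\kappa M_a .
\]
Hence $\Xi M_a=0$, which forces $M_a=0$ and $P_a^2=P_e(P_e+\kappa)$.

On $\ker P_a$ the eigenvalues of $P_e$ lie in $\{0,-\kappa\}$. On its
orthogonal complement, anticommutation shows that $P_e$ has trace
$-\frac\kappa2\rank P_a$. Since $\tr P_e=0$, we obtain $P_a=P_e=0$. Thus
$P=0$ and $M=0$, a contradiction.

\emph{Case 2: $\delta\ne0$, after passing to the mirror if necessary.}
By (f), $\beta'\ne0$. If $\delta'=0$, then (d) gives $\gamma'=0$, and so
$\beta'=0$. Hence $\delta'\ne0$, and (d) gives $\gamma=\rho\delta$,
$\gamma'=\rho\delta'$ for a real number $\rho$.

Let $e,e'$ be the unit vectors along $\delta,\delta'$. From now on we
identify each of our vectors with its coefficient along $e$ or $e'$, and
write $P=P_e$, $P'=P'_{e'}$. Thus $\delta,\delta'>0$ and
\[
 \alpha=(1-\lambda\rho)\delta,\quad\beta=(1+\mu\rho)\delta,\quad
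 \alpha'=(1-\mu\rho)\delta',\quad\beta'=(1+\lambda\rho)\delta'.
\]
By (f) and its mirror, $\mu\alpha^2<\lambda\beta'^2$ and
$\lambda\alpha'^2<\mu\beta^2$. So $\beta\beta'\ne0$, and
$(\alpha,\alpha')\ne s(\beta,\beta')$ for $s\ge1$. Taking $s=1$ gives
$\rho\ne0$. Taking $s=2$ and using (g) and its mirror gives $M(e,e')=0$.

Fix a unit vector $b\perp e'$ and put $\xi=M(e,b)$. By (c) and its
polarized mirror,
\begin{equation}\label{eq:xi}
 P\xi=\mu\gamma\xi,\qquad P'\xi=-\mu\gamma'\xi .
\end{equation}
For $a\perp e$, polarizing (c) gives $PM(a,e')=-\lambda\gamma M(a,e')$.
The two eigenvalues of $P$ differ, so $M_{e'}'^{\,T}\xi=0$.

\emph{Suppose that $\lambda\ne\mu$.} Comparing (e) at $(e,b)$ and at
$(e,e')$ gives $|M(e,b)|^2=4\rho\delta'^2$ for every unit $b\perp e'$.
Hence $\xi\ne0$ and $M_eM_e^T\xi=4\rho\delta'^2\xi$. Put $X=\mu\delta^2$
and $Y=\lambda\delta'^2$. Applied to $\xi$, identity (b) at $e$ and its
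mirror at $e'$ give two expressions for an eigenvalue of
$\frac{\lambda}{2\rho}q_W$:
\[
 2\mu(2\rho-1+\lambda\rho)X+(4-2\mu-2\lambda\mu\rho)Y
 =2\lambda(1+\mu\rho)X+(4\mu\rho+2\lambda-2\lambda\mu\rho)Y .
\]
This says that $(2\mu\rho-1)(X-Y)=0$. Its mirror is
$(2\lambda\rho-1)(X-Y)=0$. So $X=Y$, and the eigenvalue is
$4X(\mu\rho+\lambda)$.

Now apply (h) to $\xi$, using
$\sigma=[2+2\lambda-\lambda(1+2\lambda)\rho]\delta$ and its mirror. After
division by $2\mu\rho X$ we find
\[
 (\mu-\lambda)(\mu\rho+\lambda)=1+2\lambda\mu(1-\rho),
 \qquad\text{that is,}\qquad\mu\rho=1+\lambda .
\]
Its mirror is $\lambda\rho=1+\mu$. Together they give
$\lambda(1+\lambda)=\mu(1+\mu)$, a contradiction.

\emph{Thus $\lambda=\mu=\frac12$.} Subtracting (f) from its mirror gives
$\delta=\delta'$. Hence $\alpha=\alpha'$, $\beta=\beta'$,
$\beta^2=\alpha^2+\frac1{16}$ and $\theta_a=\theta_b=5\alpha+\beta$.
Suppose that $5\alpha+\beta\ne0$. Then $P=P'$ by \eqref{eq:bal}, and
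\eqref{eq:xi} gives $\xi=0$. Evaluate \eqref{eq:z0} at $y=e+sb$, where
\[
 C=\alpha+s^2\beta,\qquad
 g=(3\alpha+s^2\beta)e+(\beta+s^2\alpha)e'+2s\beta b .
\]
By \eqref{eq:q2}, the coefficients of $s^2$ in the four terms of
\eqref{eq:z0} are
\begin{gather*}
 (5\alpha+\beta)\bigl(8\alpha\beta+4\beta^2-\tfrac18\bigr),\qquad
 \tfrac14(3\alpha+\beta),\qquad
 -(48\alpha^2\beta+36\alpha\beta^2+12\beta^3),\\
 \bigl(10\alpha^2+6\beta^2+\tfrac12\bigr)(\alpha+\beta)-8\alpha\beta^2 .
\end{gather*}
Their sum is
$2(5\alpha+\beta)(\alpha^2-\beta^2)+\frac58(\alpha+\beta)=\beta/2\ne0$.
This contradiction shows that $\theta=0$.
\end{proof}

\section{Exceptional Radial Cubics}\label{sec:rad}

In this section $F$ has the form \eqref{eq:nf}, with $J=J_d$, $H=J_0$ and
$n_1=\dim Z$. We regard $Z\oplus W$ as a module over the subalgebra $J$,
and write $T_x$ for the restriction of $L_x$ to it.

\subsection{The module identities}
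Equation \eqref{eq:min} now reads $\ip{x^2}{x^3}=8|x|^2F$. Take its
Hessian. For $x$ in a subalgebra, we obtain on the orthogonal complement
of that subalgebra
\begin{equation}\label{eq:op}
 L_{x^3}+\{L_x,L_{x^2}\}+2L_x^3=2|x|^2L_x+4F(x).
\end{equation}
Define $B_z:H\to W$ by $B_z\eta=u_\eta z$.

\begin{lemma}\label{lem:module}
For $\eta\in H$ and $z\in Z$,
\begin{gather}
 u_\eta^Tu_\eta=|\eta|^2,\qquad S_\eta u_\eta=-2u_{\eta*\eta},\qquad
 S_\eta^2-S_{\eta*\eta}=\tfrac13\bigl(|\eta|^2+2u_\eta u_\eta^T\bigr),\label{eq:R}\\
 B_z^TB_z=|z|^2,\qquad N_zB_z=0,\qquad N_z^2+B_zB_z^T=|z|^2 .\label{eq:N}
\end{gather}
\end{lemma}

\begin{proof}
For $x\in J$ one has $x^2=2x^\#$ and $x^3=2(|x|^2x-x\bullet x\bullet x)$.
So \eqref{eq:op} becomes
$T_x^3+\{T_x,T_{x^\#}\}=T_{x\bullet x\bullet x}+2\det x$. Take
$x=t\one+\eta$, and put $D=T_\one$, $Y=T_\eta$, $Y_2=T_{\eta*\eta}$. By
\eqref{eq:jordan}, the coefficient of $t$ is
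\[
 DY^2+YDY+Y^2D-2Y^2+\{D,Y_2\}-3Y_2=|\eta|^2\bigl(\tfrac13D^2+D-1\bigr).
\]
The operator $D$ is $-2$ on $Z$ and $1$ on $W$. The three blocks of this
equation are \eqref{eq:R}.

Next take $x=t\one+z$ in the subalgebra $\R\one\oplus Z$. Here
$x^2=(2t^2-\frac23|z|^2)\one-4tz$, $x^3=\frac43|x|^2x$ and
$F=t^3-t|z|^2$. On $H\oplus W$ put $D=L_\one=\operatorname{diag}(-1,1)$
and $Y=L_z$. The coefficient of $t$ in \eqref{eq:op} gives
$DY^2+YDY+Y^2D-4Y^2=\frac13|z|^2(D-4)$. Its three blocks are \eqref{eq:N}.
\end{proof}

By \eqref{eq:N}, the matrices
$\bigl(\begin{smallmatrix}0&B_z^T\\B_z&N_z\end{smallmatrix}\bigr)$ form a
symmetric Clifford system on $H\oplus W$. This is Tkachev's hidden Clifford
structure \cite[Proposition~3.3]{TkClass}. It gives
\begin{equation}\label{eq:HR}
 n_1-1\le\varrho(n_1+3d+1),
\end{equation}
where $\varrho$ is the Hurwitz--Radon function.

\subsection{Frames and a quaternion relation}
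Put $\Omega(\eta,\xi)=u_\eta^Tu_\xi-\ip{\eta}{\xi}$. By \eqref{eq:R}, this
is a skew operator on $Z$, and it is skew in $(\eta,\xi)$. The operator
$u_\eta^Tu_{\eta*\eta}=-\frac12u_\eta^TS_\eta u_\eta$ is symmetric, so
$\Omega(\eta,\eta*\eta)=0$. Polarization gives
\begin{equation}\label{eq:cyc}
 \Omega(\eta,\xi*\zeta)+\Omega(\xi,\zeta*\eta)+\Omega(\zeta,\eta*\xi)=0 .
\end{equation}

Fix a Jordan frame $c_1,c_2,c_3$, and let $\mathfrak a\subset H$ be the
plane of diagonal elements $\eta=\sum\eta_kc_k$. Below, $(i,j,k)$ is always
a cyclic permutation of $(1,2,3)$. Let $J^k$ be the off-diagonal Peirce
space in positions $i,j$, and put $f_k=c_i-c_j$ and $h_k=\one-3c_k$. Then
$\eta*\xi=-\frac12\eta_k\xi$ for $\eta\in\mathfrak a$ and $\xi\in J^k$.

\begin{lemma}\label{lem:frame}
The map $\eta\otimes z\mapsto u_\eta z$ embeds $\mathfrak a\otimes Z$
isometrically onto a subspace $W_0\subset W$, and
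\begin{equation}\label{eq:diag}
 S_\eta u_\xi=-2u_{\eta*\xi}\qquad(\eta,\xi\in\mathfrak a).
\end{equation}
There is an orthogonal splitting $W=W_0\oplus M_1\oplus M_2\oplus M_3$ with
$\dim M_k=d$ and $S_\eta|_{M_k}=\eta_k$. For $\xi\in J^k$,
\begin{equation}\label{eq:off}
 u_\xi=u_{f_k}\omega_\xi+m_\xi,\qquad
 \omega_\xi=\tfrac12\Omega(f_k,\xi),\qquad m_\xi Z\subset M_k .
\end{equation}
\end{lemma}

\begin{proof}
For generic $\eta\in\mathfrak a$, the elements $\eta$ and $\xi=\eta*\eta$
span $\mathfrak a$. So $\Omega$ vanishes on $\mathfrak a$, which is the
first claim.

The expression $K(\eta,\xi)=S_\eta u_\xi+2u_{\eta*\xi}$ is skew in its
arguments. Apply the third identity of \eqref{eq:R} to $u_\eta$. With
$\xi=\eta*\eta$, this gives
$-2S_\eta u_\xi-S_\xi u_\eta=|\eta|^2u_\eta$. By \eqref{eq:jordan}, this
says that $K(\eta,\xi)=0$. This proves \eqref{eq:diag}.

Thus $W_0^\perp$ is invariant under $S_{\mathfrak a}$. On it,
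$t\one+\eta\mapsto t+S_\eta$ is a Jordan representation of the diagonal
algebra $\R^3$, and the $M_k$ are the images of the $c_k$. The operator
$L_\eta$ is trace-free on $V$, on $J$ and on $W_0$. So the $M_k$ have equal
dimension, which is $d$ because $\dim W=2n_1+3d$.

An element $\xi\in J^k$ is diagonal in some frame containing $c_k$. In that
frame \eqref{eq:diag} gives $S_{h_k}u_\xi=-2u_\xi$. The $(-2)$-eigenspace
of $S_{h_k}$ is $u_{f_k}Z\oplus M_k$. This proves \eqref{eq:off}.
\end{proof}

Call $(\xi_1,\xi_2,\xi_3)$ a \emph{standard triple} if $\xi_k\in J^k$,
$|\xi_k|^2=2$ and $2\xi_i\bullet\xi_j=\xi_k$. By alternativity of $\K_d$,
any $\xi_i\in J^i$ and $\xi_j\in J^j$ of this length extend to one.

\begin{lemma}\label{lem:quat}
For a standard triple, the skew operators $\omega_k=\omega_{\xi_k}$ satisfy
\begin{equation}\label{eq:quat}
 \omega_i\omega_j=-\omega_j\omega_i=-\omega_k,\qquad\omega_k^2=-\Pi,
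\end{equation}
where $\Pi$ is an orthogonal projection independent of $k$.
\end{lemma}

\begin{proof}
Since $\ip{f_i}{f_j}=-1$ and $M_i\perp M_j$, formula \eqref{eq:off} gives
$\Omega(\xi_i,\xi_j)=\omega_i\omega_j$. This operator is skew, so $\omega_i$
and $\omega_j$ anticommute. Equation \eqref{eq:cyc} for $f_k,\xi_i,\xi_j$
reads $\omega_k+\Omega(\xi_i,\xi_j)=0$. It follows that every
$-\omega_k^2$ equals $\Pi=\omega_1\omega_2\omega_3$. Finally
$\Pi\omega_j=-\omega_i^2\omega_j=\omega_i\omega_k=\omega_j$, so $\Pi^2=\Pi$.
\end{proof}

\begin{proposition}\label{prop:types}
Either $n_1\le1$, or $(n_1,d)=(4,1)$. In the latter case $\Pi$ is the
identity and all $m_\xi$ vanish.
\end{proposition}

\begin{proof}
Let $d\ge2$. Fix a standard triple, and choose $\xi\in J^1$ orthogonal to
$\xi_1$ with $|\xi|^2=2$. Every $\zeta\in J^1$ of this length lies in a
standard triple with $\xi_2$, so $\omega_\zeta^2=\omega_2^2=-\Pi$.
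Polarization shows that $\omega_\xi$ anticommutes with $\omega_1$. It also
anticommutes with $\omega_2$ and with $\omega_3$, so it commutes with
$\omega_1=-\omega_2\omega_3$. Hence $\omega_\xi\omega_1=0$ and
$\Pi=\omega_\xi^2\omega_1^2=0$.

This holds for every standard triple, so $\omega_\xi=0$ on every $J^k$. By
\eqref{eq:off}, $\Omega(\mathfrak a,H)=0$. Since the frame was arbitrary,
$\Omega=0$. So $H\otimes Z$ embeds isometrically in $W$. This gives
$(3d+2)n_1\le2n_1+3d$, that is, $n_1\le1$.

Let $d=1$. By \eqref{eq:quat}, the image of $\Pi$ is a quaternionic vector
space. By \eqref{eq:R} and \eqref{eq:off},
$m_{\xi_k}^Tm_{\xi_k}=2(1-\Pi)$, and $\dim M_k=1$. Hence $n_1=4s$ or
$n_1=4s+1$, where $4s=\rank\Pi$.

Now use \eqref{eq:HR}. If $n_1=4s+1$, it reads $4s\le\varrho(4s+5)=1$, so
$s=0$. If $n_1=4s$, it reads $4s-1\le\varrho(4s+4)$. This fails for
$s\ge2$, since $\varrho(12)=4$, $\varrho(16)=9$ and
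$\varrho(m)\le2\log_2m+2$.
\end{proof}

\subsection{Uniqueness in each type}
\begin{proposition}\label{prop:unique}
For given $(n_1,d)$ there is at most one cubic \eqref{eq:nf} up to
congruence. There is none for $(n_1,d)=(0,8)$.
\end{proposition}

\begin{proof}
\emph{The case $n_1=0$.} Only $S$ occurs, and Lemma~\ref{lem:rep} applies
by \eqref{eq:R}.

\emph{The case $n_1=1$.} For a unit vector $z$, the isometry $B_z:H\to W$
is onto. So $N_z=0$ by \eqref{eq:N}. The trilinear form
$\ip{S_\eta u_\xi z+2u_{\eta*\xi}z}{u_\zeta z}$ is skew in $(\eta,\xi)$ and
symmetric in $(\xi,\zeta)$. Hence it vanishes, and this determines $S$.

\emph{The case $(n_1,d)=(4,1)$.} Fix a frame and a standard triple. The
operators $\omega_k$ on $Z=\R^4$ are determined by \eqref{eq:quat} up to
isometry. Formula \eqref{eq:off} then determines $u$, and shows that
$W_0=u_HZ$.

For $\eta\in\mathfrak a$, \eqref{eq:diag} determines $S_\eta$ on $W_0$. The
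identity $S_\xi u_\eta=-4u_{\eta*\xi}-S_\eta u_\xi$ then determines every
$S_\xi$ on $W_0$, and shows that $W_0$ is invariant. On $M=W_0^\perp$,
Lemma~\ref{lem:rep} identifies $S$ with the action on $\R^3$. So the module
is unique. Moreover, every line in $M$ is $M_k$ for some frame.

It remains to find $N$. Put $G(m)=\frac12\ip{N_zw}{w}$ for $m=z+w$, and let
$T=T_{c_k}$. Since $c_k^\#=0$, the terms of degree three in $m$ in
\eqref{eq:min} at $c_k+m$ give
\[
 2\ip{T^2m}{\nabla G}+\Hess G(Tm,Tm)=2G .
\]
Use coordinates diagonalizing $T$. The left side multiplies a monomial with
eigenvalues $t_1,t_2,t_3$ by $\sum t_i^2+(\sum t_i)^2$. This is at least $4$
when two of the eigenvalues equal $1$, so no such monomial occurs in $G$.
Now $T=\frac13(T_\one-T_{h_k})$ is the identity on $u_{f_k}Z\oplus M_k$.
Therefore
\begin{equation}\label{eq:iso}
 \ip{N_zw}{w'}=0\qquad(w,w'\in u_{f_k}Z\oplus M_k).
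\end{equation}
As the frame varies, this gives $\ip{N_za}{a}=0$ for all $a\in M$. Hence
$N_zM\subset W_0$.

Let $a\in M_k$ be a unit vector. By \eqref{eq:iso}, $N_za=u_{h_k}\phi z$
for an operator $\phi$ on $Z$. By \eqref{eq:N}, $N_za$ is orthogonal to
$u_{h_k}z$, $u_{\xi_i}z$ and $u_{\xi_j}z$. Since $\ip{h_k}{f_i}$ and
$\ip{h_k}{f_j}$ are nonzero, $\phi z$ is orthogonal to $z$, $\omega_iz$ and
$\omega_jz$. So $\phi z\in\R\omega_kz$ for every $z$. As $|N_za|=|z|$ by
\eqref{eq:N}, we conclude that $\phi=\pm\omega_k/\sqrt6$.

Thus, for each unit vector $a\in M$, the map $z\mapsto N_za$ is determined
up to sign. For two solutions $N$, the relative sign is constant on the
unit sphere of $M$, by connectedness. It is removed by the module
automorphism that is $-1$ on $M$ and the identity on $Z\oplus W_0$.

Finally, $N_z$ has rank $11-5=6$ for $z\ne0$, by \eqref{eq:N}. It
interchanges $M$ and $N_zM$, with $N_z^2=|z|^2$ on $M$. So it vanishes on
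the orthogonal complement of $M\oplus N_zM$, and $N_z|_M$ determines $N_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rad}]
By Propositions~\ref{prop:nf}, \ref{prop:types} and~\ref{prop:unique}, an
exceptional cubic is a Cartan cubic or is the unique cubic of one of the
types
\[
 (0,5),\ (0,8),\ (0,14),\ (1,5),\ (1,8),\ (1,14),\ (1,26),\ (4,5).
\]
The second, third and fourth rows of Table~\ref{tab} are exceptional radial
cubics of these types \cite[Section~6]{TkClass}, \cite[Section~6.11]{NTV}.
The twelve ambient dimensions are distinct.
\end{proof}

\section{Nonradial Cubics and the Complete List}\label{sec:end}

\begin{proposition}\label{prop:nonrad}
A nonradial harmonic minimal cubic is congruent to $\det x+\frac16u^*xu$
on $(J_d)_0\oplus\K_d^3$ for some $d\in\{1,2,4\}$.
\end{proposition}

\begin{proof}
Use Proposition~\ref{prop:cui}. The cubic $F|_B$ is harmonic, has
$|\nabla F|=\frac12|b|^2$, and has at least three variables. By Cartan's
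theorem \cite{Cartan}, we may identify $B$ with $(J_d)_0$ so that
$b^2=\sqrt6\,b*b$. Then $\dim U=3d$, and $S_b=\sqrt6\,M_b$ satisfies the
hypothesis of Lemma~\ref{lem:rep}. Hence $d\le4$ and $U=\K_d^3$. By the
grading,
\[
 F(b+u)=\tfrac16\ip{b^2}{b}+\tfrac12\ip{M_bu}{u}
 =\tfrac{\sqrt6}2\bigl(\det b+\tfrac16u^*bu\bigr).\qedhere
\]
\end{proof}

These are the three models of \cite[Section~11.1]{Cui}, which uses half the
trace metric.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:nf} and Theorem~\ref{thm:harm}, $F$ is harmonic
under each of the three hypotheses. Apply Theorem~\ref{thm:rad} if $F$ is
radial, and Proposition~\ref{prop:nonrad} otherwise. Radiality and the
ambient dimension distinguish the fifteen cubics.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
By Theorem~\ref{thm:main}, it suffices to know the answer for each listed
cubic. The Cartan cones minimize exactly for $N=14,26$; see
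\cite{Lawlor,Wang} and \cite[Section~6]{Cui}. Cui proves the stated Clifford
range and the entries in rows two to four in \cite[Section~10]{Cui}, and the
last row in \cite[Section~11.1]{Cui}. He also proves strict minimality in
every minimizing case. The least dimension is that of the Clifford cubic
with $(m,r)=(4,4)$, for which $N=13$.
\end{proof}

\end{document}
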